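# A counterexample to the $\sigma_k$-Yamabe problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth metrics on the sphere, arbitrarily $C^\infty$ close to the round metric, whose conformal classes contain no metric of constant $\sigma_k$-curvature. They exist in every sufficiently large even dimension $n$, with $k$ a fixed amount below $n/2$. Thus the $\sigma_k$-Yamabe problem in the positive cone has a negative answer in general.

## 1. Introduction

In this paper we show that the basic augmented Hessian equation of conformal geometry need not have a solution.

Augmented Hessian equations have the form $F[D^2v-A(\cdot,v,Dv)]=B(\cdot,v,Dv)$. For concave $F$ and regular $A$, under suitable structure conditions, Jiang and Trudinger [14] reduce the Dirichlet problem to the existence of a subsolution and a supersolution. In the main geometric example the derivative estimates are also available, but no such pair is given, and the difficulty lies in the bound for the solution itself.

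Let $(M^n,g)$ be a closed manifold with Schouten tensor $A_g=\frac1{n-2}\big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\big)$. The Schouten tensor of $e^{-2v}g$ is the augmented Hessian
$$A_g[v]=\nabla^2v+dv\otimes dv-\tfrac12|dv|^2g+A_g .$$
Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Let $F$ be the multiple of $\sigma_k^{1/k}$ with $F(\frac12I)=1$. The *$\sigma_k$-Yamabe problem*, which originates with Viaclovsky [24], asks whether the equation
$$F(g^{-1}A_g[v])=e^{-2v},\qquad g^{-1}A_g[v]\in\Gamma_k, \tag{1.1}$$
has a solution whenever $g^{-1}A_g\in\Gamma_k$. For $k=1$ it is the Yamabe problem in the positive case.

We now state our main theorem.

**Theorem 1.1.** *Let $N$ be a sufficiently large even integer, let $k\ge k_0(N)$, and put $n=2k+2N$. There is a smooth family of $C^\infty$ metrics $g_t$ on $\mathbb S^n$, with $g_0$ the round metric, such that for all small $t>0$ no $C^2$ metric conformal to $g_t$ has constant $\sigma_k$-curvature.*

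For small $t$ the tensor $A_{g_t}$ is positive definite, and so is $A_{g_t}[v]$ at a minimum of $v$. A conformal metric of constant $\sigma_k$-curvature would therefore, after scaling, be a smooth solution of (1.1). It suffices to exclude these.

Historically, the answers have been affirmative. Following Chang, Gursky and Yang [5], equation (1.1) was solved for $k=2$ in [11, 21], on locally conformally flat manifolds in [12, 17], and for $k\ge n/2$ in [13, 23, 18]. In the remaining case, $3\le k<n/2$ without conformal flatness, it is not variational [3].

Recently Chen, Gao and Wu [6] proved existence and compactness up to a dimension depending on $k$, and showed that compactness fails above it. See [9, 10] for $k=2$, and [25] for compactness under a non-vanishing condition on the Weyl tensor. For $k=1,2$, existence survives the loss of compactness. Theorem 1.1 shows that in general it does not.

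The idea is as follows. For a perturbation $th$ of $g_0$, a solution must be close to a round metric $z$. The round metrics form the hyperbolic space $\mathbb H^{n+1}$, and $z$ must nearly be a critical point of a reduced energy $E$, quadratic in $h$. We choose $h$ so that the critical set of $E$ is an infinite sequence of circles. Since (1.1) is not variational, the next terms of the reduced equation are not closed forms, and they can be made to point along each circle without vanishing. There are two such terms. One is cubic in $h$. The other has order $t^k$, comes from a degenerate Green's function, and dominates on the circles near infinity.

The reduction to finite dimensions and the use of perturbations $f\,W_{ikjl}x_kx_l$ follow Ambrosetti–Malchiodi [1] and Brendle [4]. Lemma 2.2 is a form of the Pohozaev sign restriction used in [15]. Radial barriers and Green's functions for these equations were developed by Li and Nguyen [18, 19]. The topology uses Asimov's round handles [2] and nested solid tori like Whitehead's.

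In Section 2 we derive the reduced equation. In Section 3 we show that every solution obeys it. In Section 4 we construct $h$. In Section 5 we compute the two circulations and prove Theorem 1.1.

## 2. The reduced equation

In this section we expand the obstruction to solving (1.1) near a round metric. Throughout,
$$N\ge10,\qquad n=2k+2N\ge200(N+4),\qquad \nu=2N/k .$$
Thus $k(2+\nu)=n$ and $(-1-\nu,1,\dots,1)\in\partial\Gamma_k$. We use the following known results.

**(T1)** ([7, Corollary 1].) A solution of (1.1) in $B_r$ satisfies $|\nabla v|^2+|\nabla^2v|\le C(r^{-2}+\sup_{B_r}e^{-2v})$ in $B_{r/2}$, where $C$ depends on the $C^4$ geometry of $g$.

**(T2)** ([17].) The entire solutions of (1.1) on Euclidean space are the round metrics. With (T1) and the Evans–Krylov theorem, suitable rescalings of a sequence of solutions that blows up therefore converge to $g_0$ in $C^3_{loc}(\mathbb R^n)$. We call such a rescaling a *bubble*.

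**(T3)** ([20].) Suppose a degenerate elliptic equation is smooth and uniformly elliptic near the jets of a smooth solution. Then a viscosity solution uniformly close to that solution is $C^{2,\alpha}$ close to it in the interior. By the implicit function theorem, this persists under small smooth changes of the equation.

**(T4)** ([22, 16].) If $V$ is $k$-convex in $B_2$, then $\int_{B_1}\sigma_j(D^2V)\le C\sup|V|^j$ for $j\le k$. These measures are weakly continuous under locally uniform convergence. Nonpositive $k$-convex solutions of $\sigma_k(D^2V)=0$ satisfy the Harnack inequality.

Write $\mathbb S^n=\mathbb R^n\cup\{\infty\}$ and $g_0=4(1+|x|^2)^{-2}|dx|^2$. A *perturbation* is a field $H$ of symmetric trace-free endomorphisms. The metric $g_H=g_0(e^H\cdot,\cdot)$ has the volume form of $g_0$.

For $z=(\mu,\xi)\in\mathbb H^{n+1}=(0,\infty)\times\mathbb R^n$, put $H_z(x)=H(\xi+\mu x)$. Differentiating $H_z$ in $z$ along $\mu(a,e)$ amounts to applying the vector field $X=ax+e$. The functions
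$$\phi_X=-\frac{n-2}{2n}\operatorname{div}_{g_0}X=\frac{n-2}{2}\,\frac{a(|x|^2-1)+2e\cdot x}{1+|x|^2}$$
form the space $\mathcal Y$ of first spherical harmonics.

Write the Schouten endomorphism of $U^{4/(n-2)}g_H$ as $\frac12I+B$, and let $p=\frac{n+2}{n-2}$. Equation (1.1) becomes
$$\mathcal N(U,H):=\frac{n-2}2U^p\sum_{j=1}^ka_j\sigma_j(B)=0,\qquad a_j=2^{j-1}\binom{n-j}{k-j}\Big/\binom{n-1}{k-1}.$$
Its first term is
$$\mathcal L_H(U)=-\Delta_{g_H}U+\tfrac{n-2}2\sigma_1(A_{g_H})U-\tfrac{n(n-2)}4U^p .$$
By Maclaurin's inequality, $\mathcal L_H(U)\ge0$ for every solution.

The linearization in $U$ at $(1,0)$ is $-\Delta-n$, with kernel $\mathcal Y$. Hence for $H$ small in $C^4$ there is a unique $U_H$ near $1$ with
$$U_H\perp\mathcal Y,\qquad \Lambda_H:=\mathcal N(U_H,H)\in\mathcal Y .$$
Let $B'(H)$ be the linear part of the corresponding $B$, and let $\mathcal W(H)$ be the linearized Weyl tensor. If $H$ is transverse traceless (TT), then $B'(H)=\mathcal PH/(2n-4)$, where $\mathcal P=\nabla^*\nabla+2$. On TT tensors, $\mathcal P$ acts as $-\Delta$ on the components in $\mathbb R^{n+1}$, and its eigenvalues are $l(l+n-1)$, $l\ge2$.

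**Lemma 2.1.** *There are $O(n+1)$-invariant forms $\mathcal E$, quadratic and bounded on $W^{2,2}$, and $\mathcal C$, cubic and bounded on $W^{2,3}$, such that*
$$\int\Lambda_H\phi_X=-\mathcal R(H,X)+O\big(|\Lambda_H|\,\|H\|_{C^4}+\|H\|_{C^4}^4\big),$$
*where*
$$\mathcal R(H,X)=2\mathcal E(H,XH)-D\mathcal C(H)XH-\frac{(n-2)a_3}6\int\phi_X\operatorname{tr}B'(H)^3 . \tag{2.1}$$
*Moreover $\mathcal E(H)>0$ if $\mathcal W(H)\neq0$. For some $e_n>0$ we have $\mathcal E=e_n\|\mathcal W\|_2^2$ on the lowest eigenspace of $\mathcal P$, and in general*
$$0\le\mathcal E(H)\le\tfrac32e_n\|\mathcal W(H)\|_2^2 . \tag{2.2}$$

*Proof.* Let $\mathcal N_0$ consist of the terms $j=1,2$ of $\mathcal N$. For $j\le2$, the conformal gradient of $\int\sigma_j(A)$ is $(n-2j)\sigma_j(A)$ on every manifold [24]. So $\mathcal N_0$ is the gradient in $U$ of a positive multiple $\mathcal F$ of
$$\frac{a_2}{n-4}\int\sigma_2(A)-\frac{k-2}{n-2}\int\sigma_1(A)+\mathrm{const}\cdot\mathrm{Vol}.$$
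Define $U^0,\Lambda^0$ as above with $\mathcal N_0$ in place of $\mathcal N$. Then $U_H-U^0=O(\|H\|^3)$, and so
$$\int(\Lambda_H-\Lambda^0)\phi_X=\frac{(n-2)a_3}6\int\phi_X\operatorname{tr}B'(H)^3+O(\|H\|^4).$$

By symmetry, $g_0$ is critical for $\mathcal F$ among all metrics. Define $\mathcal E$ and $\mathcal C$ by the Taylor expansion
$$J(H):=\mathcal F(U^0,H)=J(0)-\mathcal E(H)+\mathcal C(H)+\cdots .$$
By stationarity, they involve only $H$ and the linear part of $U^0$, which gives their boundedness. Invariance of $\mathcal F$ under the flow of $X$ gives
$$DJ(H)XH=\int\Lambda^0(\phi_XU^0-XU^0),$$
and the expansion follows.

By diffeomorphism invariance, $\mathcal E(H)$ depends only on the TT part of $H$. For $H$ TT, the quadratic part of $\int R_{g_H}$ is $-\frac14\langle\mathcal PH,H\rangle$. Hence $\mathcal E(H)$ is a positive multiple of
$$\frac1{n-1}\Big(\frac{k-1}{n-4}-\frac{k-2}{n-2}\Big)\langle\mathcal PH,H\rangle+\frac{a_2}{(n-4)(n-2)^2}\|\mathcal PH\|_2^2 ,$$
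in which both coefficients are positive. The linearized Bach tensor is $-(\nabla^*\nabla+n)B'(H)$, so $\|\mathcal W(H)\|_2^2$ is a multiple of $\langle\mathcal P(\mathcal P+n-2)H,H\rangle$. Since $\mathcal P\ge2(n+1)$, (2.2) follows on each eigenspace. ∎

Let $\rho$ be the $g_0$-distance to $\infty$, and let $B_\rho$ denote the balls centred there. Consider a sequence of smooth perturbations, with the index suppressed, such that
$$\sup|H|\to0,\qquad|\nabla^jH|\le C\delta\rho^{-N-j}\quad(j\le4),\qquad\delta\to0 . \tag{2.3}$$
Cut $H$ off in $B_{2\delta^{5/n}}$ to obtain $H_*$, and put $U_*=U_{H_*}$ and $\Lambda=\Lambda_{H_*}$. Since $n\ge200(N+4)$,
$$\|H_*\|_{C^4}+\|U_*-1\|_{C^3}\le\delta^{0.95},\qquad\|H\|_{W^{3,3}}\le C\delta,\qquad\|H-H_*\|_{W^{3,q}}\le\delta^{0.95+5/q}\quad(q=2,3).$$
Lemma 2.1 then gives
$$\int\Lambda\phi_X=-\mathcal R(H,X)+O(\delta^{0.95}|\Lambda|+\delta^{3.8}),\qquad|\Lambda|\le C\delta^2 . \tag{2.4}$$

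Fix a smooth concave nondecreasing function $\beta$, with $\beta(s)=s$ for $s\le2$ and $\beta$ constant for $s\ge4$. If $U\to1$ in $C^3_{loc}(\mathbb R^n)$, then by Brouwer's theorem a change of variables $x\mapsto\xi+\mu x$ tending to the identity achieves $\beta(U)\perp\mathcal Y$. We always make this normalization.

**Lemma 2.2.** *Assume (2.3). Let $U^{4/(n-2)}g_H$ solve (1.1), with $U\to1$ in $C^3_{loc}(\mathbb R^n)$. Then $Z=\beta(U)-U_*$ is $O(\delta^2)$ locally uniformly in $\mathbb R^n$, and*
$$\int_{B_\rho}|Z|\le C\delta^2\rho^2\quad\text{for all }\rho,\qquad\mathcal E(H,x\cdot DH)\le o(\delta^2). \tag{2.5}$$

*Proof.* Put
$$f=\beta'(U)\mathcal L_H(U)-\beta''(U)|\nabla U|^2\ge0,\qquad f_*=\mathcal L_{H_*}(U_*)-\Lambda .$$
The function $f_*$ is at least quadratic in the tensor $B$ of $(U_*,H_*)$, so $\|f_*\|_{3/2}\le C\delta^2$. The difference $\mathcal L_H(\beta(U))-f$ is bounded by $C(1+|R_{g_H}|)$ and supported in $\{U\ge2\}$, where $|Z|\ge\frac12$. Also $\mathcal L_H(U_*)-\mathcal L_{H_*}(U_*)$ is $O(\delta^5)$ in $L^1$. Therefore
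$$-\Delta_{g_H}Z-nZ=f-f_*-\Lambda+e,\qquad\|e\|_1\le o(1)\|Z\|_1+C\|Z\|_2^2+C\delta^5 . \tag{2.6}$$

Let $T=\|Z\|_1+\delta^2$, which tends to $0$. Integrating (2.6) gives $\|f\|_1\le CT$, and so $\|\Delta_{g_H}Z\|_1\le CT$. By the Green's function estimates for uniformly elliptic operators in divergence form, $Z/T$ is bounded in $W^{1,1}$ and in weak $L^{n/(n-2)}$. As $Z$ is bounded, $\|Z\|_2^2=o(T)$.

On compact subsets of $\mathbb R^n$, $Z$ solves a uniformly elliptic linear equation with right side $-\Lambda$. There $|Z|_{C^2}\le CT$, and hence $f-f_*=o(T)$. So along a subsequence $(f-f_*)/T$ converges to a point mass $m\delta_\infty$. We have $m\ge0$, because $f\ge0$ and $f_*/T$ is bounded in $L^{3/2}$. In the limit,
$$-(\Delta+n)Z_\infty=m\delta_\infty-\lim\Lambda/T,\qquad Z_\infty\perp\mathcal Y .$$
Testing with $\phi_X$ for $X=x$, and using (2.4), gives
$$\tfrac{n-2}2\,m=-\lim2\mathcal E(H,x\cdot DH)/T .$$

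If $\delta^2/T\to0$, then $m=0$ and $Z_\infty=0$, although $\|Z_\infty\|_1=1$. Hence $T\le C\delta^2$, and all the assertions follow. ∎

## 3. Estimates in the neck region

In this section we show that every solution is close to a single round metric, and we compute the force exerted on it by the rest of the manifold.

Let $g_t=g_{H_t}$, where $H_t=th+t^2h'+t^{k-1}h''$ and $h,h',h''$ are smooth. Assume that for some Lipschitz function $\ell\ge0$ on $\mathbb S^n$, with $\ell(\infty)>0$,
$$|\nabla^jh|+|\nabla^jh'|+|\nabla^jh''|\le C\ell^{N-j}\quad(j\le N),\qquad|\mathcal W(h)|\ge c\,\ell^{N-2}. \tag{3.1}$$

We need two facts on radial functions. First, averaging over the rotations that fix the radial direction shows that
$$\Xi(A):=A_{\rho\rho}+\frac{1+\nu}{n-1}(\operatorname{tr}A-A_{\rho\rho})>0\quad\text{for }A\in\Gamma_k .$$
Second, if $\mathsf g>0$ is nonincreasing and $G'(0)=0$, then in Euclidean space
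$$G''+\frac{1+\nu}\rho G'=\mathsf g\quad\Longrightarrow\quad D^2G-\frac{\mathsf g}{2+\nu}I\in\overline\Gamma_k , \tag{3.2}$$
because $G'/\rho\ge\mathsf g/(2+\nu)$.

Suppose $\ell(\xi)=0$. Express $h$ in the coordinates $y=(x-\xi)/|x-\xi|^2$, and let $A_\xi$ be its linearized Schouten tensor at $|dy|^2$. Then $|A_\xi|\le C(1+|y|)^{-N-2}$. Let $V_\xi$ be the viscosity solution of
$$D^2V+A_\xi\in\partial\Gamma_k\quad\text{in }\mathbb R^n,\qquad V(\infty)=0 . \tag{3.3}$$

Adding a small multiple of a decaying $G$ from (3.2) makes a subsolution strict. So the comparison principle holds, and Perron's method gives a unique continuous solution [8]. If $A_\xi$ is changed by at most $\mathsf g(|y|)$, the same barrier shows that $V$ changes by at most
$$C|y|^{-\nu}\int_0^\infty s^{1+\nu}\mathsf g(s)\,ds . \tag{3.4}$$

Since $V_\xi+C|y|^2$ is $k$-convex, $\sigma_k(D^2V_\xi)$ is a signed measure by (T4). Its first moment is
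$$\mathbf p(\xi)=\int_{\mathbb R^n}y\,\sigma_k(D^2V_\xi).$$
The integral converges by the argument for (3.10) below.

**Theorem 3.1.** *Suppose (1.1) is solvable for $g_t$ along a sequence $t\to0^+$. Then along a subsequence there are points $z=(\mu,\xi)$, with $\mu+|\xi|\le C$ and $\ell(\xi)\le C\mu$, for which the following holds. Put $H=(H_t)_z$, $\delta=t\mu^N$ and $\mathfrak m=t^k\mu^{2N}$. For each fixed $X$,*
$$|\mathcal R(H,X)|\le C(\mathfrak m+\delta^{3.8}). \tag{3.5}$$
*If $\mathfrak m\ge\delta^4$, then $\mu\to0$, $\xi\to\xi_\infty$, and for $e\in\mathbb R^n$*
$$\mathcal R(H,e)=-c_*\mu\,\mathfrak m\,\big(\mathbf p(\xi_\infty)\cdot e+o(1)\big)+O(\delta^{3.8}), \tag{3.6}$$
*where $c_*>0$ depends only on $n$ and $k$.*

*Proof.* **Step 1. The position of a bubble.** Suppose a bubble has centre $x_0$ and scale $\mu$, with $\mu/\ell(x_0)\to0$. Use stereographic coordinates centred at $x_0$. A diffeomorphism supported within distance $\ell(x_0)$ of $x_0$, and quadratic near $x_0$, together with a conformal factor, removes the constant and linear terms of $H_t$ at $x_0$. At the scale $\ell(x_0)$ it differs from the identity by $O(t\ell(x_0)^N)$.

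After rescaling by $\mu$, (2.3) holds with $\delta=t\mu^2\ell(x_0)^{N-2}$. Moreover $H/\delta$ converges to a homogeneous quadratic polynomial $H_\infty$, and $\mathcal W(H_\infty)\ne0$ by (3.1). Then $\mathcal E(H_\infty,x\cdot DH_\infty)=2\mathcal E(H_\infty)>0$, contrary to (2.5). So every bubble has $\ell(x_0)\le C\mu$.

Write the solutions as $w^{-2}g_t$. If $\min w\to0$, let $z$ correspond to the bubble at a minimum of $w$. Otherwise the solutions converge to a round metric, by (T1) and (T2), and we take this as $z$. After normalizing $z$ as in Section 2, the solution becomes $U^{4/(n-2)}g_H=e^{-2v}g_H$, where
$$|\nabla^jH|\le Ct(\mu/\bar\rho)^N\bar\rho^{-j},\qquad\bar\rho=(\rho^2+\mu^2)^{1/2}.$$
Lemma 2.2 applies with $\delta=t\mu^N$. In Steps 2 and 3 we prove
$$|v|\le Ct(\mu/\bar\rho)^\nu+C\delta^{0.95}. \tag{3.7}$$
If $\mu\not\to0$, this follows from the implicit function theorem. So assume $\mu\to0$.

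**Step 2. There is no second bubble.** We claim that, for each small $\epsilon>0$ and any radii $\rho_0\ge\mu$ tending to $0$, eventually
$$\max_{\partial B_{\rho_0}}v>-4\epsilon/\nu . \tag{3.8}$$

Define $\rho_3$ by $K\rho_3^{2+\nu}=\epsilon\rho_0^\nu$, with $K$ large and fixed. Then $\rho_3\gg\rho_0$ and $\rho_3^n\ge c\mu^{2N}\gg\delta^2$. Since $\mathcal L_H(U)\ge0$, the local maximum principle for $(1-U)_+$ and (2.5) give, on $\partial B_{\rho_3}$,
$$v\le C\delta^2\rho_3^{2-n}+C\delta^{0.95}=o(\rho_3^2).$$

On $[\rho_0,\rho_3]$ define $\Psi$ by $\Psi(\rho_3)=0$ and
$$\Psi'=\epsilon\rho_0^\nu\rho^{-1-\nu}\big(2+(\rho_0/\rho)^\nu-(\rho/\rho_3)^{2+\nu}\big).$$
Then $\Psi\ge-3\epsilon/\nu$, and
$$\Xi(A_{g_H}[\Psi])\le(-\nu\epsilon+C\epsilon^2+Ct)(\rho_0/\rho)^{2\nu}\rho^{-2}-2K+C<0 .$$
So $v-\Psi$ has no interior maximum. If (3.8) failed, we would have $v\le\Psi+o(\rho_3^2)$. This gives $\int_{B_{\rho_3}}|Z|\ge c\rho_3^{n+2}$, which contradicts (2.5). The claim is proved.

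Suppose now that $\operatorname{dist}(\cdot,\xi)/w$ is unbounded. The usual point selection yields a second bubble, disjoint from the first, of scale at least $c\mu$. Apply Green's formula for the conformal Laplacian of $g_t$ to $w^{-(n-2)/2}$, using $\mathcal L\ge0$. At points with $\rho=\mu$, the first bubble contributes $1-o(1)$ to $U$, and the second contributes at least $c>0$. This contradicts (3.8) with $\rho_0=\mu$.

Hence $e^{-v}\le C/\bar\rho$. By (T1), and then (3.8),
$$|\nabla v|^2+|\nabla^2v|\le C\bar\rho^{-2},\qquad e^{-v}\le C . \tag{3.9}$$

**Step 3. The size of $v$.** Let $G$ solve the equation in (3.2), with $G(1)=0$ and
$$\mathsf g=\mu^{2\nu}\bar\rho^{-2-2\nu}+\mu^\nu\bar\rho^{-1-\nu}.$$
On a small fixed ball $B_{\rho_*}$ we have
$$|G|+\bar\rho|G'|\le C(\mu/\bar\rho)^\nu\le C\rho_*\mathsf g,\qquad G'^2\le C\mathsf g,\qquad|A_{g_H}-\tfrac12g_H|\le Ct\mathsf g .$$

Let $\Psi=-aG+b(2\rho_*^2-\rho^2)$. Here $b\ge0$, $a\ge Kt$ with $K$ large, and $a$, $\rho_*$, $b\rho_*^2$ are small. By (3.2),
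$$\pm\big(g_H^{-1}A_{g_H}[\mp\Psi]-\tfrac12I\big)-c(a\mathsf g+b)I\in\overline\Gamma_k .$$
Since $F$ is superadditive, it follows that

- $e^{-2v}\ge1+c(a\mathsf g+b)$ at an interior minimum of $v+\Psi$;
- $e^{-2v}\le1-c(a\mathsf g+b)$ at an interior maximum of $v-\Psi$.

For $b$ large, both are impossible by (3.9). Letting $a$ and $\rho_*$ tend to $0$, we conclude that $v\to0$ uniformly.

Now fix $\rho_*$ and take $a=Kt$. Let $b\ge0$ be least such that $|v|\le\Psi$ in $B_{\rho_*}$, so that $b\to0$. At an interior contact point we would have $|e^{-2v}-1|\le3\Psi\le C\rho_*(a\mathsf g+b)$, which is excluded. So either $b=0$, or the contact is on $\partial B_{\rho_*}$, where $|v|\le C\delta^{0.95}$. This proves (3.7).

**Step 4. Proof of (3.5).** Put $\rho_1=K\max(\mathfrak m,\delta^4)^{1/n}$, and note that $\mathfrak m^{(2+\nu)/n}=t\mu^\nu$. For $K$ large, (3.7) makes $|v|/\rho^2$ as small as we please on $\rho\ge\rho_1/2$. Apply (T3) on each annulus, rescaled to unit size with $v$ divided by $\rho^2$. It shows that $|\nabla v|/\rho$ and $|\nabla^2v|$ are also small on $\rho\ge\rho_1$.

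Let $\chi$ vanish on $B_{\rho_1}$ and equal $1$ outside $B_{2\rho_1}$. Put $\zeta=\chi(U-U_*)$ and $[\zeta]=|\zeta|+|\nabla\zeta|+|\nabla^2\zeta|$. Then
$$-(\Delta+n)\zeta=-\Lambda+O\big(\mathbf 1_{B_{2\rho_1}}+\delta^{0.95}[\zeta]+[\zeta]^2\big),$$
and the component of $\zeta$ in $\mathcal Y$ is $O(\rho_1^n)$. Since $[\zeta]$ is small, the $L^{10/9}$ estimate gives $\|[\zeta]\|_{10/9}\le C\rho_1^{0.9n}$. Hence
$$\int[\zeta]^2\le C\rho_1^n,\qquad\delta^{0.95}\int[\zeta]\le C\delta^{1/2}\rho_1^n .$$
Projecting the equation on $\mathcal Y$ gives $|\Lambda|\le C\rho_1^n$. With (2.4), this proves (3.5).

**Step 5. Proof of (3.6).** Let $\mathfrak m\ge\delta^4$, so that $\mu\le t$. Put $\hat U=U-\chi(U_*-1)$, and regard it as a conformal factor for the *round* metric. In that conformal class $\sigma_k$ is variational [24], so
$$\int\mathcal N(\hat U,0)(\phi_X\hat U-X\hat U)=0 .$$
Outside $B_{2\rho_1}$ we have $\mathcal N(\hat U,0)=-\Lambda+O(\delta^{0.95}[\zeta])$. On $B_{2\rho_1}\setminus B_{\rho_1}$ it is $O(\delta^{1/2})$. Therefore
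$$\int\Lambda\phi_X=\int_{B_{\rho_1}}\big(\mathcal N(U,0)-\mathcal N(U,H)\big)(\phi_XU-XU)+O(\delta^{1/2}\mathfrak m),$$
and the error is $o(\mu\mathfrak m)$.

In the coordinates $y$, the solution is $4\mu^2\mathsf w^{-2}e^H|dy|^2$, where $\mathsf w=e^v(1+\mu^2|y|^2)$. Let $\mathsf A$ and $\mathsf A^0$ be the Schouten matrices of $\mathsf w^{-2}e^H|dy|^2$ and $\mathsf w^{-2}|dy|^2$ in orthonormal frames. Thus
$$\mathsf A^0=\mathsf wD^2\mathsf w-\tfrac12|D\mathsf w|^2I,\qquad F(\mathsf A)=4\mu^2 .$$
For $X=e$, the integral over $B_{\rho_1}$ equals
$$c_*\mu^{2N+1}\int\big(\sigma_k(\mathsf A^0)-\sigma_k(\mathsf A)\big)\,\vartheta\,dy .$$
Here $|\vartheta|\le C(1+|y|)$, and $\vartheta\to e\cdot y$ locally uniformly.

Where $1+|y|\approx T$ in $B_{\rho_1}$, (3.7) and (3.9) give
$$|\mathsf w-1|\le CtT^{-\nu},\qquad|\mathsf A-\mathsf A^0|\le CtT^{-N-2}.$$
So $D^2\mathsf w+CtT^{-\nu-2}I\ge\mathsf A/\mathsf w$, and (T4) gives $\int\sigma_j(\mathsf A)\le CT^n(tT^{-\nu-2})^j$. Mixed $\sigma_k$ of matrices in $\overline\Gamma_k$ are nonnegative, so $|\sigma_k(\mathsf A+S)-\sigma_k(\mathsf A)|\le C\sum_{j\ge1}|S|^j\sigma_{k-j}(\mathsf A)$. Hence
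$$\int_{1+|y|\approx T}|\sigma_k(\mathsf A^0)-\sigma_k(\mathsf A)|\le Ct^kT^{\nu-N}. \tag{3.10}$$
It therefore suffices to pass to the limit on compact sets.

Applying (T1) on arbitrarily large balls shows that $D^2\mathsf w\to0$ locally uniformly. By interpolation, $|D\mathsf w|^2=o(t)$. So $V=(\mathsf w-1)/t$ satisfies
$$\mathsf A^0/t=D^2V+o(1),\qquad\mathsf A/t=D^2V+A_{\xi_\infty}+o(1),\qquad F(\mathsf A/t)\to0 ,$$
and $|V|\le C(1+|y|)^{-\nu}+o(1)$. Its upper and lower relaxed limits are a subsolution and a supersolution of (3.3). By comparison, $V\to V_{\xi_\infty}$ locally uniformly. By (T4), $t^{-k}\sigma_k(\mathsf A^0)\to\sigma_k(D^2V_{\xi_\infty})$ weakly. With (2.4), this proves (3.6). ∎

## 4. Construction of the perturbation

In this section we construct $h$ so that the critical set of $E(z)=\mathcal E(h_z)$ consists of circles.

Write $x=(x',x'')\in\mathbb R^q\times\mathbb R^4$, with $q=n-4$ and $r=|x'|$. Identify the hyperbolic half-space $\mathbb H=\{(r,x'')\}$ with $\{\xi'=0\}\subset\mathbb H^{n+1}$. Let $\theta$ be the polar angle in the $(x''_1,x''_2)$ plane. An *orbit* is a circle along which only $\theta$ varies. The *degree* of a function is its degree as a trigonometric polynomial in $\theta$.

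### A function with only critical circles

Let $\hat\varphi=r^2a(|x|)$, where $a>0$ equals $|x|^{-7/4}$ near $0$ and a multiple of $|x|^{-4}$ near $\infty$. We require that the only critical point of $|x|^2a$ be its maximum at $|x|=1$.

**Lemma 4.1.** *There is a smooth function $\Theta$ on $\mathbb H$, supported in $\{|x''|\le2r,\ |x|\le2\}$ and invariant under $x\mapsto e^{-4}x$ near $0$, with the following properties. The function $e^\Theta$ has finite degree. The critical set of $\hat\varphi e^\Theta$ consists of nondegenerate orbits, one in each period near $0$.*

*Proof.* We first attach a round handle $S^1\times D^1\times D^2$ to $T=S^1\times D^3$. We attach it orientably along two circles in $\partial T$, a longitude and a small circle. Splitting $S^1$ into two arcs presents it as a $1$-handle followed by a $2$-handle. The $2$-handle runs once over the $1$-handle of $T$ and cancels it. So the result $T'$ is again $S^1\times D^3$, and the core of $T$ is null-homotopic in $T'$.

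Homotopic circles in a $4$-manifold are isotopic. Hence the region between any two solid tori nested in this way carries a function, constant on each boundary component, whose critical set is one nondegenerate circle.

Put $\varsigma=-\log|x|$ and $G=|x''|^2/r^2-b(\varsigma)$. Here $b$ is nondecreasing, $b=\varsigma$ for $\varsigma\le\frac23$, and $b=1$ for large $\varsigma$. The hypersurface $\Sigma=\{G=0\}$ is a copy of $\mathbb R^4$ with a cylindrical end. Exhaust it by solid tori, obtained by adding a small $1$-handle, periodically, to each ball $\{\varsigma\le4j\}$. On the first torus take a function with a circle of maxima, and between consecutive tori take the function above. This gives $f$ on $\Sigma$ with only nondegenerate critical circles, decreasing by $1$ over each period.

We may assume that these circles are orbits. Indeed, isotope the periodic circle to an orbit in the quotient $S^1\times S^3$, lift the isotopy to the end, and then move the finitely many remaining circles.

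Let $\kappa$ be supported in $[-\frac12,\frac12]$, with a nondegenerate maximum at $0$ and no other critical point in $(-\frac12,\frac12)$. Put $\Theta=K\kappa(G)+\Theta_1$. Here $\Theta_1$ is supported in $|G|\le\frac14$ and periodic on the end, and on $|G|\le\frac18$ the function $\log\hat\varphi+\Theta_1$ is the extension of $f$ that is constant along the fibres of a collar. For $K$ large, the critical points of $\log\hat\varphi+\Theta$ in $|G|\le\frac14$ are those of $f$.

There are no others. Use the coordinates $(\varsigma,x''/r)$. In $G<-\frac14$ the $\varsigma$-derivative is negative. In $G>\frac14$ the derivative in $|x''|/r$ is negative off the axis, and the $\varsigma$-derivative is positive on the axis.

Finally, replace $e^\Theta$ by a high partial sum of its Fourier series. This is a $C^3$ small change, and it preserves the value and the vanishing gradient on each critical orbit. ∎

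We next change the end of this function so that it gives a smooth tensor. In the periodic range write $\Theta=\Theta(\tau,\eta)$, where $\tau=-\log\hat\varphi$ and $\eta=e^{4\tau}x''$. It has period $1$ in $\tau$ and is supported in some ball $|\eta|<b_0$.

Put $s=x''_4$. Let $\lambda(x'')\ge0$ be smooth, equal to $e^{-1/(N|s|)}$ on $|x''|\le b_0+1$ and to $1$ for large $|x''|$. For a large $R\in e^{4\mathbb N}$, define $\varphi_*=R^{1/4}\hat\varphi(x/R)$ outside a fixed ball. For $|x|\le cR$, define
$$\varphi_*=r^2\langle x\rangle^{-7/4}\,\Upsilon(\lambda^{N-2}+r^{N-2}).$$
Here $\langle x\rangle$ is a smoothing of $\max(|x|,b_0+3)$ with logarithmic derivative in $[0,1]$. The function $\Upsilon$ is nondecreasing, equals $1$ on $[1,\infty)$, and is linear near $0$ with slope $\langle0\rangle^{7/4}$.

For $|x|\le cR$ we have $r\partial_r\log\varphi_*\ge\frac14$, so $\tau=-\log\varphi_*$ and $x''$ are coordinates there. Embed the tube $\{|\eta|\le b_0\}$ by
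$$x''=e^{-4\tau}\eta\quad(\tau\ll0),\qquad x''=\big(\eta_1,\eta_2,\eta_3,(\tau-\eta_4-b_0-2)^{-1}\big)\quad(\tau\gg0),$$
interpolating convexly in between. Transplant $\Theta(\tau,\eta)$ to this tube, and continue it by $\Theta(x/R)$. Then $\varphi_*e^\Theta$ still has only nondegenerate critical orbits.

We call $\tau\gg0$ the *thin part* of the tube. There, with $\varrho=r/\lambda$,
$$\varphi_*e^\Theta=e^{-1/s}\varrho^2\big(1+\varrho^{N-2}+Q(1/s,x_1'',x_2'',x_3'',\varrho^2)\big).$$
The function $Q$ is periodic in $1/s$, supported in $c\le\varrho\le\frac12$, and bounded in $C^\infty$ uniformly in $N$.

Approximate $Q$ in $C^3$, on $\varrho\le2$, by a polynomial in $\varrho^2$. Keep its $1$-jet at the value of $\varrho$ taken on the critical orbits. The degree of this polynomial can be fixed independently of $N$. We now fix an even $N$, larger than its degree in $\varrho$, such that $\varrho^{N-2}$ dominates the polynomial and its derivative for $\varrho\ge2$.

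For small $s$ we substitute the polynomial for $Q$, interpolating over one period and cutting it off at a small fixed value of $r$. This creates no critical points. Call the resulting function $\varphi_0$. It is comparable to $\varphi_*$. Since $\lambda$ vanishes to infinite order at $s=0$, the function $r^{-2}\varphi_0$ is smooth on $\mathbb R^n$.

Let $C_j$ be the critical orbits of $\varphi_0$, and let $\gamma_j=\varphi_0|_{C_j}$. In the thin part $C_j$ has height $r=\mu_j\to0$, and $\gamma_j\approx\mu_j^N$. These orbits converge to a circle $C_\infty\subset\{r=s=0\}$. Fix $L\ge4$ such that $\varphi_0$ has degree at most $L/2$.

### The tensor

Let $\mathbb W$ be the five-dimensional space of algebraic Weyl tensors on $\mathbb R^4$ that are odd under $x_1\mapsto-x_1$. We place $\lfloor q/4\rfloor$ equal copies of $W\in\mathbb W$ in diagonal blocks of $\mathbb R^q$, scaled so that the norm is preserved. Then
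$$|W(e,\cdot,\cdot,\cdot)|\le Cn^{-1/2}|W||e| . \tag{4.1}$$
The tensor $Y_W=r^{-2}W_{ikjl}x'_kx'_l$ is TT on $S^{q-1}$, and its components are harmonics of degree $2$.

Take an orthonormal pair $\mathbf a_1,\mathbf b_1$ in the first block such that
$$\mathcal Q(W)=|W(\cdot,\mathbf a_1,\mathbf a_1,\mathbf b_1)|^2$$
is not identically zero on $\mathbb W$. Let $\mathbf a_2,\mathbf b_2$ be the first two basis vectors of the second block. Put $\mathbf a=\mathbf a_1+i\mathbf a_2$ and $\mathbf b=\mathbf b_1+i\mathbf b_2$, and define
$$\alpha=(\mathbf a\cdot x')\mathbf b-(\mathbf b\cdot x')\mathbf a,\qquad Y_4=r^{-4}\operatorname{Re}\big[(\mathbf a\cdot x')^2\alpha\otimes\alpha\big].$$
Since $\mathbf a,\mathbf b$ span an isotropic plane, $Y_4$ is TT on $S^{q-1}$, with components harmonics of degree $4$. For some $c>0$,
$$\int_{S^{q-1}}\operatorname{tr}Y_W^3=0,\qquad\int_{S^{q-1}}\operatorname{tr}(Y_W^2Y_4)=c\,\mathcal Q(W). \tag{4.2}$$

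The first identity follows by reflecting the first coordinate of each block. For the second, use that $\int_{S^{q-1}}PP'$ is a positive multiple of $P(\partial)P'$ when $P$ is harmonic and $P,P'$ are homogeneous of the same degree. This involves only the restriction of $r^4Y_W^2$ to the isotropic plane. There its quadratic form is $e\mapsto\det(e,x')^2\sum_iW(e_i,x',\mathbf a,\mathbf b)^2$, and the pairing equals $40\sum_iW(e_i,\mathbf a,\mathbf a,\mathbf b)^2$. The second block contributes nothing, because each nonzero component of $W\in\mathbb W$ has exactly one index equal to $1$.

The form $\mathcal Q$ has rank at most $3$. So we can choose orthonormal $W_0,\dots,W_3\in\mathbb W$ with $W_0,W_2\in\ker\mathcal Q$ and $\mathcal Q(W_1)>0$.

Choose functions $\chi_j$, independent of $\theta$, with disjoint supports away from the axis of rotation, such that $\chi_j=1$ and $d\chi_j=0$ on $C_j$. Far out in the thin part, take $\chi_j$ to be $(r/\mu_j)^2(2-(r/\mu_j)^2)$, times a cut-off of fixed size in $(x_1'',x_2'',x_3'',1/s)$, times a fixed cut-off in $r$. For the other orbits take ordinary cut-offs, repeated periodically.

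Let $\mathcal U_L$ be the space of functions $\sum_{l=0}^Lc_le^{il\theta}$, with $c_0$ real, whose coefficients are affine in invariant coordinates transverse to $C_j$. Far out, these coordinates are $(r/\mu_j)^2$, $|(x_1'',x_2'')|$, $x_3''$ and $1/s$, centred on $C_j$. Taking real parts identifies $\mathcal U_L$ with the $1$-jets along $C_j$ of real functions of degree at most $L$.

For a bounded sequence $u=(u_j)$ in $\mathcal U_L$, and $1\le\beta\le2$, put
$$\zeta_\beta[u]=\sum_j\gamma_j^\beta\chi_je^{i\theta}u_j .$$
We regard it as $\mathbb W$-valued by identifying $1,i$ with $W_1,W_2$.

Let $\varphi_3=\chi\cos(\theta+\log r)$, where $\chi$ is an invariant cut-off supported away from the $C_j$ and the axis, and not identically zero on the vertical cylinder over $C_\infty$. We define
$$\begin{gathered}\varphi=\varphi_0W_0+\varepsilon_1\zeta_1[1+u]+\varepsilon_2\varphi_3W_3,\qquad\psi=\sum_j\gamma_j\chi_j^2\sin2\theta,\\ h=Y_\varphi+\varepsilon_3\psi Y_4 .\end{gathered} \tag{4.3}$$
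The tensor $h$ is smooth on $\mathbb S^n$. Near $\infty$ it is a quadratic polynomial in the inverted coordinates. It satisfies the upper bounds in (3.1) with $\ell=\min(1,r+\lambda)$.

Let $\varphi^0$ denote $\varphi$ when $u=0$. Fix $\varepsilon_1,\varepsilon_2>0$ so small that the critical set of $|\varphi^0|$ still consists of the nondegenerate orbits $C_j$. We also require, on the cylinder over $C_\infty$,
$$\lim_{R\to\infty}\int_0^{2\pi}\!\!\int_0^\infty\partial_r\varphi^0\cdot\partial_\theta\varphi^0\,dr\,d\theta\ne0 . \tag{4.4}$$
This can be arranged because $\varphi_3$ contributes a positive multiple of $\varepsilon_2^2$.

### The reduced energy in high dimensions

None of these choices depends on $n$. From here through Lemma 5.1, $o(1)$ refers to $n\to\infty$, uniformly in $R$ and $j$.

We call a function $f$ on $\mathbb H$ *tame at $u_0$ with bound $\gamma$* if
$$|\nabla^jf|\le\gamma\,e^{K\operatorname{dist}(\cdot,u_0)}\qquad(j\le6),$$
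where $K$ is a fixed large constant depending only on $N$. The functions $\varphi$ and $\psi$ are tame at every $u_0$ with bound $C\varphi_*(u_0)$. The function $\zeta_\beta[u]$ is tame on $C_j$ with bound $C\gamma_j^\beta\|u\|$.

The nearest point of $\mathbb H$ to $z=(\mu,\xi)$ is $\hat z=(\hat\mu,\xi'')$, where $\hat\mu^2=\mu^2+|\xi'|^2$.

**Lemma 4.2.** *There are constants $c_n>0$ with the following property. If $f,\tilde f:\mathbb H\to\mathbb W$ are tame at $\hat z$ with bound $1$, then the function*
$$c_n^{-1}\mathcal E\big((Y_f)_z,(Y_{\tilde f})_z\big)-(\mu/\hat\mu)^4f(\hat z)\cdot\tilde f(\hat z)$$
*and its first two hyperbolic derivatives in $z$ are $o(1)(\mu/\hat\mu)^4$.*

*Proof.* By a similarity we may take $\hat z=(1,0)$. Expand the Euclidean linearized Weyl tensor of $Y_f=(r^{-2}f)_{ikjl}x_k'x_l'$ by the product rule. The Hessian of a function of $(r,x'')$ is a multiple of $I$, which contributes nothing to a Weyl tensor, plus a matrix of rank at most $5$. By (4.1),
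$$\mathcal W(Y_f)=c_0r^{-2}f+O(n^{-1/2})\,r^{-2}\big(|f|+|\nabla f|+|\nabla^2f|\big), \tag{4.5}$$
with an absolute constant $c_0\ne0$. Likewise, the directional derivatives of $\mathcal W(Y_f)$ of order $j\le4$ are bounded by $Cr^{-2-j}e^{K\operatorname{dist}}$, with $C$ independent of $n$.

We have $\mathcal W((Y_f)_z)(x)=\mu^2\mathcal W(Y_f)(\xi+\mu x)$. For the normalized volume of $g_0$, $|x|\to1$ in probability, and $x\cdot e\to0$ for each unit vector $e$. So the point of $\mathbb H$ determined by $\xi+\mu x$ tends to $\hat z$ in probability. All fixed moments of $|x|$ and of $|\xi'+\mu x'|^{-1}$ remain bounded.

Hence $\mu^{-2}\mathcal W((Y_f)_z)=c_0f(\hat z)+o(1)$ in $L^2$. The same formula holds for the Weyl tensor of $4r^2(1+|x|^2)^{-2}Y_{f(\hat z)}$. That tensor lies in the lowest eigenspace of $\mathcal P$, and its energy is $c_n|f(\hat z)|^2$. So (2.2) gives the estimate without derivatives.

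Inequality (2.2) also bounds the derivatives in $z$ of order at most $3$ by $C\mu^4$. Interpolation completes the proof. ∎

When $\hat z$ lies in the thin part, we measure derivatives and distances in the *adapted frame*
$$\mu\partial_\mu,\quad\mu\partial_{\xi'},\quad\partial_{\xi_1''},\quad\partial_{\xi''_2},\quad\partial_{\xi''_3},\quad s^2\partial_s .$$
Elsewhere the adapted frame is the hyperbolic one.

For the functions constructed above, Lemma 4.2 also holds in the adapted frame. Indeed, derivatives in $\xi''$ fall on $f$ and $\tilde f$. Applying $\partial_{x''_1},\partial_{x''_2},\partial_{x''_3}$ or $s(\hat z)^2\partial_s$ preserves tameness at $\hat z$, with a comparable bound. Within distance $\frac12\log(1/\hat\mu)$ of $\hat z$ this is clear from the formulae, and beyond that distance $r^{-1}\le e^{3\operatorname{dist}}$. The third derivatives are bounded in the same way.

**Lemma 4.3.** *Let $n$ be large and $|\varepsilon_3|\le\varepsilon(n)$. There is $u$, with $\|u\|=o(1)$, such that $h$ satisfies (3.1) and the following hold.*

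*(i) Each $C_j$ is critical for $E$, and in the adapted frame*
$$|dE|\ge cE\min\{1,\operatorname{dist}(z,\textstyle\bigcup C_j)\},\qquad E\approx c_n(\mu/\hat\mu)^4\varphi_*(\hat z)^2 .$$

*(ii) Let $f_j(\theta)$ have degree at most $3L+3$, with $|f_j|\le C\gamma_j^{1+\beta}$. Then there is a bounded sequence $\tilde u$ in $\mathcal U_{3L+3}$ such that $\tilde h=Y_{\zeta_\beta[\tilde u]}$ satisfies $2\mathcal E(h_z,\tilde h_z)=f_j$ on each $C_j$.*

*Proof.* Choose $\varepsilon(n)$ so small that the last term of $h$ is absorbed in the errors in Lemma 4.2 and (4.5). Then (4.5) gives the lower bound in (3.1).

For $z\in\mathbb H$, Schur's lemma for $O(q)$ shows that
$$\mathcal E\big((fY_W)_z,(\tilde fY_{\tilde W})_z\big)=I_z(f,\tilde f)\,W\cdot\tilde W,$$
where $I$ is symmetric and commutes with rotations in $\theta$. It also shows that there is no cross term with $Y_4$. The function $\zeta=\zeta_1[1+u]$ contains only the modes $e^{il\theta}$ with $1\le l\le L+1$, so $I(\zeta,\bar\zeta)$ has degree at most $L$. Hence $E|_{\mathbb H}$ has degree at most $L$.

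By Lemma 4.2, the $1$-jet of $(c_n^{-1}E-|\varphi^0|^2)/(\varepsilon_1\gamma_j)^2$ along $C_j$ is that of $2\operatorname{Re}u_j+|u_j|^2$, up to an error. The error is a quadratic polynomial in $u\in\ell^\infty(\mathcal U_L)$ and is $o(1)$ on the unit ball. By the contraction principle, some $u=o(1)$ makes all these jets vanish.

The derivatives of $E$ normal to $\mathbb H$ vanish, by the symmetry $x'\mapsto-x'$. So each $C_j$ is critical. Up to a constant, $\log E$ is $C^2$ close to
$$\log|\varphi^0(\hat z)|^2-4\log\cosh\operatorname{dist}(z,\mathbb H),$$
and (i) follows.

In (ii), the function $2\mathcal E(h_z,\tilde h_z)$ has degree at most $3L+3$ on $\mathbb H$, for the same reason. Its $1$-jet along $C_j$ is $2c_n\varepsilon_1\gamma_j^{1+\beta}\big(\operatorname{Re}\tilde u_j+o(1)\|\tilde u\|\big)$. This linear map is invertible. ∎

## 5. Circulations and the nonexistence theorem

In this section we show that neither of the two non-variational terms is exact along our circles, and we then prove Theorem 1.1. Let $\omega$ be the $1$-form on $\mathbb H^{n+1}$ given by the last term of (2.1):
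$$\omega_z(X)=\frac{(n-2)a_3}6\int\phi_X\operatorname{tr}B'(h_z)^3 .$$

**Lemma 5.1.** *After decreasing $\varepsilon(n)$, we have $\oint_{C_j}\omega=c_n'\varepsilon_3\gamma_j^3(1+o(1))$, where $c_n'\ne0$ is independent of $j$.*

*Proof.* For $z\in\mathbb H$, the corresponding round metric is $\cosh^{-2}d\,(g_{\mathbb H}+g_{S^{q-1}})$, where $d=\operatorname{dist}(\cdot,z)$. The tensor $h$ is TT for this metric. If the components of $Y$ are harmonics of degree $l$, then $\mathcal P(fY)=n(\mathcal D_lf)Y$, where
$$n\mathcal D_lf=\cosh^2d\,\big(-\Delta_{\mathbb H}f+(n-2)\tanh d\ \partial_df+l(l+q-2)f\big).$$
In normal coordinates $\mathbf u$ at $z$,
$$\mathcal D_lf=lf(z)+(l+1)\,df(\mathbf u)+O(n^{-1}+|\mathbf u|^2).$$

By (4.2), up to a nonzero factor depending only on $n$ and to terms in $\varepsilon_3^2$ and $\varepsilon_3^3$,
$$\omega_z(e)=\varepsilon_3\int_{\mathbb H}\frac{\tanh d}{d}\,(e\cdot\mathbf u)\;\mathcal Q(\mathcal D_2\varphi)\,\mathcal D_4\psi\;\cosh^{-n}d .$$
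The weight is asymptotically Gaussian with variance $1/n$. After normalization, the integral is therefore
$$\big(24\,\psi\,d\mathcal Q(\varphi)+20\,\mathcal Q(\varphi)\,d\psi\big)(e),$$
with an error of $o(1)$ times the product of the three tame bounds.

In the thin part $C_j$ has hyperbolic length of order $1/\mu_j$, so we must improve this error. Split $\varphi$ and $\psi$ into even and odd parts under the reflection in $\theta$ that fixes $z$. For $e$ tangent to $C_j$, only terms with an odd factor contribute. The odd parts are tame at $z$ with bound $C\mu_j\gamma_j$. So in every case the integrated error is $o(\gamma_j^3)$, and the higher terms in $\varepsilon_3$ contribute at most $C(n)\varepsilon_3^2\gamma_j^3$.

The main term integrates to $4\oint\psi\,d\mathcal Q(\varphi)$. On $C_j$ we have $\psi=\gamma_j\sin2\theta$ and $\mathcal Q(\varphi)=\varepsilon_1^2\gamma_j^2\mathcal Q(W_1)(\cos^2\theta+o(1))$. The lemma follows. ∎

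**Lemma 5.2.** *Let $n$ be large, and then let $R$ be large. There is a trigonometric polynomial $\mathcal K$ of degree at most $2L+2$, with mean $\overline{\mathcal K}\ne0$, such that*
$$|\mathbf p(\xi)\cdot\partial_\theta\xi-\mathcal K(\theta)|\le\tfrac12|\overline{\mathcal K}|\qquad\text{on }C_\infty .$$
*The sign of $\overline{\mathcal K}$ does not depend on $\varepsilon_3$.*

*Proof.* In Steps 1 and 2, $n$ is fixed and constants are independent of $R$. Put $\kappa=\frac14-\nu>0$.

Inversion about $\xi\in C_\infty$ preserves the form of $h$ and acts isometrically on $\mathbb H$. Hence $A=A_\xi=-\Delta_yh/(2n-4)$ has the same form. In particular $\operatorname{tr}A=0$ and $Ay=0$, and $fA$ is divergence free for every function $f(|y'|,y'')$. Moreover
$$|A|\le C(|y|+R^{-1})^{-9/4}\quad(|y|\le1),\qquad|A|\le C|y|^{-N-2}\quad(|y|\ge1),$$
with the corresponding bounds for derivatives.

**Step 1. The function $V=V_\xi$ is nearly radial.** For $R^{-1}\le a\le1$, let $V^a$ solve (3.3) with $A$ cut off between $|y|=a$ and $|y|=2a$. By (3.4),
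$$|V-V^a|\le Ca^{-\kappa}|y|^{-\nu}.$$

The function $V^a$ is subharmonic, hence nonpositive, and it solves $\sigma_k=0$ outside $B_{2a}(0)$. By comparison with $|y|^{-\nu}$, the minimum of $-|y|^\nu V^a$ on spheres is nondecreasing there, and the maximum is nonincreasing. By (T4), the two are comparable on $|y|=4a$.

So we may compare $V^a$ with its reflection in any plane at distance at least $Ka$ from $0$, with $K$ large. This gives $V^a(y_1)\ge V^a(y_2)$ whenever $|y_2|\ge4a$ and $|y_1|\ge|y_2|+2Ka$. Consequently
$$V^a=-M^a|y|^{-\nu}\big(1+O(a/|y|)\big)\qquad(|y|\ge4a).$$
Put $M=M^1$. Then $|M^a-M|\le Ca^{-\kappa}$, and $M\le CR^\kappa$ by (3.4).

We also have $M\ge cR^\kappa$. Indeed, $|D^2V+A|\le\Delta V$ as measures, because $k\ge2$. On an open set at scale $1/R$, outside the tube, $h$ is $|y|^{-9/4}(W_0)_{ikjl}y_ky_l$ to leading order, so that $|A|\approx R^{9/4}$ there. Pairing with a divergence free cut-off of $A$ gives
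$$\int_{B_{K/R}(0)}\Delta V\ge cR^{9/4-n}.$$
The average of $A$ over $O(n)$ vanishes, so the spherical mean $\overline V$ is $k$-convex. Thus $\rho^{1+\nu}\overline V'$ is nondecreasing, and it is at least $cR^\kappa$ for $\rho\ge K/R$. This gives the lower bound.

Changing $\xi$ changes $A$ by at most $C(|y|+R^{-1})^{-5/4}$ in $|y|\le1$. By (3.4), $M$ therefore varies by at most $C$ along $C_\infty$.

Put $V_0=-M|y|^{-\nu}$ and $T=R\min(|y|,1)$. Choosing $Ra=T^{3/4}$ gives $|V-V_0|\le CT^{-3\kappa/4}|V_0|$ for $T\ge K$. Near $D^2V_0$ the boundary $\partial\Gamma_k$ is smooth, and the equation is uniformly elliptic. By (T3) and the Schauder estimates, after increasing $K$,
$$|D^2(V-V_0)|\le CT^{-3\kappa/4}|D^2V_0|\qquad(|y|\ge K/R). \tag{5.1}$$

**Step 2. The first moment.** Let $S=I-(2+\nu)y\otimes y/|y|^2$, so that $D^2V_0=\nu M|y|^{-\nu-2}S$. Since $A$ is tangential and trace-free,
$$D\sigma_k(S)A=0,\qquad D^2\sigma_k(S)(A,\cdot)=-\tfrac2k\tbinom{n-3}{k-2}\langle A,\cdot\rangle .$$
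Expanding $\sigma_k(D^2V+A)=0$, we obtain for $|y|\ge K/R$, with some $c>0$,
$$\sigma_k(D^2V)=cM^{k-2}|y|^{4+2\nu-n}\big(|A|^2+2\langle A,D^2(V-V_0)\rangle\big)+O\big(T^{-3\kappa/2}|A||D^2V_0|^{k-1}\big).$$

Multiply by $y''$ and by a radial cut-off, and integrate. The mixed term vanishes, since $fA$ is divergence free. The error term contributes $O(M^kR^{-5\kappa/2})$. The ball $B_{2K/R}(0)$ contributes $O(M^k/R)$, by (T4). Both are $o(M^{k-2})$ as $R\to\infty$. So the $y''$-components of $\mathbf p$ are
$$\mathbf p''(\xi)=cM^{k-2}\big(\mathbf k(\xi)+o_R(1)\big),\qquad\mathbf k(\xi)=\int y''|A_\xi|^2|y|^{4+2\nu-n}dy . \tag{5.2}$$
The function $\mathbf k\cdot\partial_\theta\xi$ is quadratic in $h$ and commutes with rotations. Its degree is therefore at most $2L+2$.

**Step 3. The circulation of $\mathbf k$.** Let $\varphi^\xi$ be $\varphi$ in the coordinates $y$, and now write $r=|y'|$. To leading order in $n$, $\Delta_yh=nr^{-2}Y_f$, where $f=r\partial_r\varphi^\xi-2\varphi^\xi$.

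In the variable $y''/r$, the weight in (5.2) is asymptotically Gaussian with variance $1/n$, and $\nu\to0$. Also $\int_0^\infty r^{2\nu}|\varphi^\xi(r,0)|^2dr$ converges uniformly in $R$ and $n$. So, up to a positive factor depending on $n$,
$$\mathbf k(\xi)=\int_0^\infty r\,\nabla_{y''}|f|^2(r,0)\,dr+o_n(1).$$

We have $\varphi^\xi=\varphi(1/r,\xi)+r^{-2}y''\cdot\nabla_\xi\varphi(1/r,\xi)+O(|y''|^2)$. Returning to the original variable $r$, and writing $D=r\partial_r$, the integral becomes
$$2\int_0^\infty(D+2)\varphi\cdot(D+4)\nabla_\xi\varphi\,\frac{dr}r .$$
Along $C_\infty$ this differs by an exact form from $4\int_0^\infty\partial_r\varphi\cdot\nabla_\xi\varphi\,dr$. By (4.4), and since $u=o_n(1)$, its circulation has a fixed sign and is bounded away from $0$ for all large $n$ and $R$.

Now take $\mathcal K=cM^{k-2}\,\mathbf k\cdot\partial_\theta\xi$, with $M$ evaluated at one point of $C_\infty$. The lemma follows from (5.2). ∎

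*Proof of Theorem 1.1.* Fix $n$ and $R$ as in Lemmas 4.3, 5.1 and 5.2, and fix a small $\varepsilon_3\ne0$. We first choose $h'$ and $h''$. Put
$$E'=2\mathcal E(h_z,h'_z),\qquad E''=2\mathcal E(h_z,h_z''),\qquad\Omega=dE'-d\,\mathcal C(h_z)-\omega .$$

On $C_j$, the function $(d\,\mathcal C+\omega)(\partial_\theta)$ has degree at most $3L+3$. In the thin part it is $O(\mu_j^{3N-1})$. By Lemma 4.3(ii) with $\beta=2-1/N$, we can choose $h'$ so that $\Omega(\partial_\theta)$ is a constant $\Omega_j$ on each $C_j$. By Lemma 5.1, $|\Omega_j|\ge c\gamma_j^3$. We choose the sign of $\varepsilon_3$ so that every $\Omega_j$ has the sign of $\overline{\mathcal K}$.

By Lemma 4.3(ii) with $\beta=1$, we choose $h''$ so that
$$\partial_\theta E''=c_*\mu_j^{2N}(\overline{\mathcal K}-\mathcal K)$$
on the orbits in the thin part. Both $h'$ and $h''$ are smooth and satisfy (3.1). This defines the metrics $g_t$ of Section 3.

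Suppose (1.1) is solvable along a sequence $t\to0^+$, and let $z$ be given by Theorem 3.1. Regard $\mathcal R((H_t)_z,\cdot)$ as a $1$-form $\mathcal R$ in $z$. Since $\ell(\xi)\le C\mu$, we have $E\approx\mu^{2N}$. In $W^{4,3}$, the tensors $h_z$ and $h_z''$ are $O(\mu^N)$, and $h'_z$ is $O(\mu^{2N-1})$. Therefore, in the hyperbolic norm, $|\Omega|+|\nabla\Omega|\le C\mu^{3N-1}$ and
$$\mathcal R=t^2dE+t^3\Omega+t^kdE''+t^{2k-2}d\,\mathcal E(h_z'')+O\big(t^4\mu^{4N-2}+t^{k+1}\mu^{3N}\big). \tag{5.3}$$

Passing to the adapted frame costs at most a factor $1/\mu$. In that frame, the first two derivatives of $E''$ and $\mathcal E(h''_z)$ are $O(\mu^{2N})$. Also, (3.5) and (3.6) give $|\mathcal R|\le C(\mathfrak m+\delta^{3.8}/\mu)$ there. By Lemma 4.3(i), $z$ lies at adapted distance
$$\mathsf d\le C(t\mu^{N-2}+t^{k-2})$$
from some $C_j$.

Now evaluate (5.3) on $\partial_\theta$. Since $C_j$ is a critical orbit, $\partial_\theta E$ vanishes to second order on it. Hence
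$$t^2\partial_\theta E=O(\delta^2\mathsf d^2)=o(\delta^3+\mathfrak m).$$
Replacing $z$ by the nearest point of $C_j$ changes $t^3\Omega(\partial_\theta)$ by $O(t^3\mu^{3N-3}\mathsf d)$, and changes $t^k\partial_\theta E''$ by $O(\mathfrak m\mathsf d)$. These errors, and the last two terms of (5.3), are also $o(\delta^3+\mathfrak m)$.

Passing to a subsequence, we distinguish two cases.

*Case 1: $\mathfrak m\le\delta^4$.* Then (3.5) gives $t^3\Omega_j=o(\delta^3)$. This is impossible, since $|t^3\Omega_j|\ge c\delta^3$.

*Case 2: $\mathfrak m\ge\delta^4$.* Then $\mu\to0$, $\mu/\mu_j\to1$ and $\xi_\infty\in C_\infty$. By (3.6),
$$t^3\Omega_j+c_*\mathfrak m\big(\overline{\mathcal K}+\mathbf p\cdot\partial_\theta\xi-\mathcal K\big)(\xi_\infty)=o(\delta^3+\mathfrak m).$$
By Lemma 5.2, both terms on the left have the sign of $\overline{\mathcal K}$. Their moduli are at least $c\delta^3$ and $c\,\mathfrak m$ respectively, which is again a contradiction.

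Hence (1.1) has no solution for $g_t$ when $t>0$ is small. ∎

**Remark 5.1.** We have not tried to make $N$ or $k_0$ explicit. The proof needs $n-2k$ to be small compared with $n$, and it uses a function that vanishes to infinite order. It does not decide the problem for a fixed small $k$, such as $k=3$, in high dimensions, nor for real analytic metrics.
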